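\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Concentration and Fourier estimates for long words]{Near-optimal concentration and Fourier estimates for long words on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a non-trivial word of length $\ell$, evaluated at independent Haar-random elements of $\U_n$. We show that for large $n$ the probability that $|\tr w|\geq\eta n$ is at most $\exp(-\eta^2n^2/\ell^{1+o(1)})$. The exponent of $\ell$ is optimal; concentration of measure gives $\ell^2$. We deduce Fourier bounds $|\E\rho(w)|\leq\rho(1)^{1-\epsilon}$ with the optimal order $\epsilon=\ell^{-1-o(1)}$ for all characters of degree $e^{O(n^2)}$, and we reduce the $L^\infty$-mixing time of word measures on $\SU_n$ from $O(\ell^2)$ to $\ell^{3/2+o(1)}$. Every factor $\ell^{o(1)}$ here is a power of $\log\ell$.

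The main step is a deterministic stability theorem for the Schwinger--Dyson equations of free Haar unitaries: if a tuple of unitaries has conjugate variables of total norm $\varepsilon$, then every non-trivial word of length $\ell$ has trace at most $\varepsilon\log^C(10\ell)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F_r$ be the free group on $x_1,\ldots,x_r$, and let $1\neq w\in F_r$ be a reduced word of length $\ell$. Substituting independent Haar-random elements of a compact group $G$ for the $x_i$ gives a random element of $G$. We denote this element by $w$ as well, and its law by $\tau_{w,G}$. Throughout the paper
\[
L:=\log(10\ell),
\]
and $c,C$ are positive absolute constants whose values may change from line to line.

Avni, Glazer and Larsen \cite{AGL} proved bounds of the form $|\E\rho(w)|\leq\rho(1)^{1-\epsilon(w)}$ for the irreducible characters $\rho$ of $\U_n$ of very small and of very large degree. Such bounds had been conjectured for all $\rho$ in \cite{AG}. Avni, Glazer, Keevash and Lifshitz \cite{AGKL} recently proved the conjecture, with $\epsilon(w)=c\ell^{-2}$ in large rank, and deduced that $\tau_{w,G}$ mixes in $L^\infty$ after $O(\ell^2)$ steps. The power word $x^\ell$ needs at least $\ell$ steps, and the correct dependence on $\ell$ is left open in \cite[Remark 1.2]{AGKL}.

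Behind this question lies a more basic one: how likely is a long word to have a large trace? Since $\tr w$ is $\ell\sqrt n$-Lipschitz, concentration of measure bounds the probability that $|\tr w|\geq\eta n$ by $\exp(-c\eta^2n^2/\ell^2)$. Our main result determines the correct power of $\ell$.

\begin{thm}[Large deviations]\label{thm:LD}
For every non-trivial word $w$ of length $\ell$ and every $\eta>0$, on $\U_n$ and on $\SU_n$,
\[
\limsup_{n\to\infty}\frac1{n^2}\log\PP\big(|\tr w|\geq\eta n\big)\leq-\frac{\eta^2}{\ell L^C}.
\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item Apart from the factor $L^C$, the bound is attained by $x^\ell$ (Proposition \ref{prop:optimal}).
\item Applying the theorem to $w(x)w(y)^{-1}$ shows that, for large $n$, every Hilbert--Schmidt ball of radius $\frac12\sqrt n$ has $\tau_{w,\SU_n}$-measure at most $\exp(-n^2/\ell L^C)$. The radii allowed by the proof of \cite[Theorem 1.1]{AGL} are exponentially small in $\ell$.
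\end{enumerate}
\end{rem}

Theorem \ref{thm:LD} leads to the following bounds on Fourier coefficients.

\begin{thm}[Fourier bounds]\label{thm:Fourier}
Let $w$ be a non-trivial word of length $\ell$, let $n$ be sufficiently large in terms of $\ell$, and let $\rho$ be an irreducible character of $\U_n$ or $\SU_n$. Write $\rho(1)=e^{Dn^2}$. Then
\[
|\E\rho(w)|\leq\rho(1)^{1-\epsilon},\qquad
\epsilon=L^{-C}\max\Big\{\frac1{(1+D)\ell},\ \frac{\min\{D,\ell\}}{\ell^2}\Big\}.
\]
\end{thm}

For bounded $D$, and for $D\geq\ell$, this gives $\epsilon\geq c/\ell L^C$, which is optimal up to the logarithms (see \S\ref{subsec:optimal}). The exponent is smallest near $D=\sqrt\ell$, and this determines our bound on the mixing time.

\begin{thm}[Mixing]\label{thm:mixing}
Let $t\geq\ell^{3/2}L^C$ and let $w_1,\ldots,w_t$ be non-trivial words of length at most $\ell$. Then the density of $\tau_{w_1,\SU_n}*\cdots*\tau_{w_t,\SU_n}$ tends to $1$ uniformly as $n\to\infty$.
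\end{thm}

\begin{rem}
Theorem \ref{thm:mixing} falls short of the linear bound asked about in \cite{AGKL}. Up to logarithms, the remaining loss comes only from the characters with $1\ll D\ll\ell$. We also treat only unitary groups, whereas \cite{AGKL} covers all compact simple Lie groups of large rank.
\end{rem}

These results rest on a deterministic theorem, which we now state. Let $(M,\tau)$ be a unital $C^*$-algebra with a tracial state. Fix $r$ unitaries in $M$, and identify each word with its value at these unitaries. A \emph{letter} is an element of $\{x_1^{\pm1},\ldots,x_r^{\pm1}\}$. For a letter $z$ and a reduced word $u=z_1\cdots z_m$, put
\begin{equation}\label{eq:S}
S_z(u):=\sum_{i=0}^m\big(1_{z_{i+1}=z}-1_{z_i=z^{-1}}\big)\,\tau(z_1\cdots z_i)\,\tau(z_{i+1}\cdots z_m),
\end{equation}
where indicators involving $z_0$ or $z_{m+1}$ are zero. The Schwinger--Dyson equations $S_z(u)=0$ force $\tau(w)=0$ for all $w\neq1$. Elements $\xi_z$ satisfying $S_z(u)=\tau(\xi_zu)$ for all $u$ are the unitary version of Voiculescu's conjugate variables \cite{Voi}.

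\begin{thm}[Stability]\label{thm:stability}
Let $\varepsilon>0$ and $\ell\geq1$. Suppose that there are elements $\xi_z\in M$ such that
\begin{equation}\label{eq:hyp}
\sum_z\|\xi_z\|\leq\varepsilon\qquad\text{and}\qquad
\sum_z|S_z(u)-\tau(\xi_zu)|\leq\frac\varepsilon\ell\quad\text{whenever }|u|\leq\ell.
\end{equation}
Then $|\tau(w)|\leq L^C\varepsilon$ for every non-trivial word $w$ of length at most $\ell$.
\end{thm}

In particular, a tuple whose conjugate variables have small total norm $\varepsilon$ satisfies no approximate group relation of length below $\exp(\varepsilon^{-c})$.

\subsection{Methods and ideas of proof}

Tilt Haar measure by $\exp(nt\operatorname{Re}\tr w)$. A typical tuple for the tilted measure satisfies (\ref{eq:hyp}) with $\varepsilon=2\ell t$. Theorem \ref{thm:stability} therefore bounds the logarithmic derivative of the Laplace transform of $\tr w$, and Theorem \ref{thm:LD} follows (\S\ref{sec:prob}).

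A direct induction on the length proves Theorem \ref{thm:stability} only for $\varepsilon=O(1/\ell)$, because (\ref{eq:S}) has up to $\ell$ quadratic terms. We instead bound the operator norm of the whole matrix $E(p,q)=\tau(p^{-1}q)$, $p\neq q$, on a subtree of the Cayley tree of $F_r$. The quadratic terms then become matrix products. However, the equations only determine $E(p,q)$ when $p^{-1}q$ is cyclically reduced. The other entries are copies of these, and a single entry may be copied about $\ell$ times.

The heart of the paper is Proposition \ref{prop:mirror}, which shows that the copying costs only a power of $\log\ell$ in operator norm. Multiplying $p$ and $q$ on the right by a common word does not change $E(p,q)$, and a suitable choice makes a whole block of pairs cyclically reduced. This moves some vertices off the tree. Using the periodicity of overlapping words, we arrange that the enlarged tree still has linear volume growth, with a constant that increases only additively. That allows an induction on scales (\S\ref{sec:stability}).

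In \S\ref{sec:Fourier} we bound $\E\rho(w)/\rho(1)$ by the expectation of a product of principal minors of $w$. Different parts of the Young diagram of $\rho$ are handled by concentration of measure, by Theorem \ref{thm:LD}, and by the trajectory method. The character bounds of \cite{AGL,AGKL} are not needed.

\subsection{Related work and further discussion}

Gibbs measures on $\U_n^r$ were studied through their Schwinger--Dyson equations by Collins, Guionnet and Maurel-Segala \cite{CGM}, for couplings that are sufficiently small in terms of the potential. For our application the size of the admissible coupling is the whole issue. Mai, Speicher and Weber \cite{MSW} showed, for self-adjoint tuples, that the existence of conjugate variables excludes exact algebraic relations. Theorem \ref{thm:stability} is a quantitative statement of this kind for group relations. Gram matrices of orbits of random unitary tuples are studied, with other aims, by Austin \cite{Aus}.

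The trajectory argument in Lemma \ref{lem:traj} is that of \cite[\S4]{AGL}, which goes back to \cite{LS}; we only keep closer track of the constants. Our combinatorial tools are classical: the logarithmic bound for triangular truncation \cite{KP}, centroid and heavy path decompositions of trees \cite{ST}, and the periodicity lemma of Fine and Wilf \cite{FW}.

\section{Preliminaries on trees and Schur multipliers}

We regard $F_r$ as a tree in which $p$ is joined to $pz$ for each letter $z$. Thus $d(p,q)=|p^{-1}q|$, and the geodesic $[p,q]$ is labelled by $p^{-1}q$. Let $B(p,R)$ be the closed ball of radius $R$ about $p$.

For $p\neq q$, let $\dir_p(q)$ be the first letter of $p^{-1}q$. There is a unique reduced factorization $p^{-1}q=a\gamma a^{-1}$ with $\gamma$ cyclically reduced. We call $\gamma$, and also the part of $[p,q]$ that it labels, the \emph{core} of $(p,q)$. The pair $(p,q)$ is \emph{reduced} if $a=1$, that is, if $\dir_p(q)\neq\dir_q(p)$.

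\begin{defn}
Let $A\geq3$ be an integer. A finite subtree $X\subseteq F_r$ is \emph{$A$-thin} if $|X\cap B(p,R)|\leq AR$ for all $p\in F_r$ and $R\geq1$.
\end{defn}

Every geodesic segment is $3$-thin.

\begin{lem}\label{lem:cells}
Let $X$ be $A$-thin and let $1\leq\delta\leq\delta'$.
\begin{enumerate}
\item If the points of $S\subseteq X$ are at mutual distance at least $\delta$, then $|S\cap B(p,R)|\leq\max\{1,4AR/\delta\}$.
\item $X$ has a partition into cells of diameter less than $2\delta$ (single points if $\delta=1$), at most $8AR/\delta$ of which meet any given ball of radius $R\geq\delta$. The cells can be colored with at most $12A\delta'/\delta$ colors so that distinct cells of the same color are more than $\delta'$ apart.
\end{enumerate}
\end{lem}

\begin{proof}
If the ball contains two points of $S$, then $R\geq\delta/2$. In that case the open balls of radius $\delta/2$ about the points of $S\cap B(p,R)$ are disjoint, lie in $B(p,2R)$, and each contain at least $\delta/2$ points of the connected set $X$. This proves (1).

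For (2), take $S$ maximal and assign each vertex to a nearest point of $S$. Cells at distance at most $\delta'$ have centers at distance at most $3\delta'$. Now apply (1) and color greedily.
\end{proof}

The \emph{Schur norm} of a matrix $m$ is the norm of entrywise multiplication $N\mapsto m\circ N$, with respect to the operator norm. It is submultiplicative. The Schur norm of $f(p)g(q)$ is at most $\|f\|_\infty\|g\|_\infty$, and that of $1_{f(p)=g(q)}$ is at most $1$. The Schur norm of a block diagonal matrix is the largest Schur norm of a block.

We use the \emph{dyadic decomposition} of the set of pairs $i<j$ in an interval of $N$ integers. This set is a disjoint union of $\lceil\log_2N\rceil$ levels. Each level is a union of rectangles $I^-\times I^+$ with disjoint sets of rows and disjoint sets of columns, where $I^-$ lies to the left of $I^+$. Writing a function as a combination of step functions, we see that for integer-valued $f,g$ bounded in absolute value by $N$,
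\begin{equation}\label{eq:BV}
\phi(f(p)+g(q))\quad\text{has Schur norm at most}\quad C\log(2N)\big(\|\phi\|_\infty+\operatorname{Var}\phi\big).
\end{equation}

\begin{lem}\label{lem:Schur}
Let $Y\subseteq F_r$ be a subtree with $N$ vertices, and let $s$ be a $\{\pm1\}$-valued function on letters. Put $\sigma(p,q):=s(\dir_p(q))$ for $p\neq q$, and $\sigma(p,p):=0$. Then $\sigma$ and $1_{d(p,q)\leq R}$ have Schur norm at most $C\log^2(2N)$ on $Y\times Y$.
\end{lem}

\begin{proof}
Choose a vertex $v$ such that all components of $Y\smallsetminus\{v\}$ have at most $N/2$ vertices, and count $\{v\}$ as one more component. The indicator of the pairs lying in different components has Schur norm at most $2$. On these pairs,
\[
\sigma(p,q)=\sigma(p,v)+1_{p=v}\,\sigma(v,q),\qquad d(p,q)=d(p,v)+d(v,q).
\]
So they contribute at most $C\log(2N)$, by (\ref{eq:BV}). The remaining pairs form a block diagonal matrix, and we conclude by induction.
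\end{proof}

\section{Class functions on thin trees}\label{sec:mirror}

In this section $\tau:F_r\to\C$ is any conjugation invariant function. Put $E(p,q):=\tau(p^{-1}q)$ for $p\neq q$, and $E(p,p):=0$. Then
\begin{equation}\label{eq:transl}
E(pu,qu)=E(p,q)\qquad\text{for all }u\in F_r.
\end{equation}
Let $E_X^R$ be the restriction of $E(p,q)1_{d(p,q)\leq R}$ to $X\times X$. Let $E_X^{R,\red}$ be obtained from $E_X^R$ by keeping only the entries at reduced pairs.

\begin{prop}\label{prop:mirror}
There is an absolute constant $C_1\in\mathbb N$ such that, for every $A$-thin tree $X$ and every $1\leq R\leq\ell$,
\[
\|E_X^R\|\leq(AL)^C\sup_Y\|E_Y^{R,\red}\|,
\]
where $Y$ ranges over the $(A+C_1)$-thin trees of diameter at most $4R$.
\end{prop}

We need two combinatorial lemmas. The first says that a vertex sees few short cores.

\begin{lem}\label{lem:cores}
Let $X$ be $A$-thin, $p\in X$ and $T\geq1$. Consider the pairs $(p,q)$ with $q\in X$ and $0<d(p,q)\leq\ell$ whose core has length less than $2T$. Together, their cores contain at most $CATL$ edges.
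\end{lem}

\begin{proof}
The points $q$ with $d(p,q)\leq1000T$ contribute at most $1000AT$ edges. Group the other points according to the power of two $N\geq500T$ with $N\leq d(p,q)<2N$, and then according to their cell in Lemma \ref{lem:cells}, with $\delta=N/200$. There are at most $CAL$ groups, so it suffices to show that each contributes $O(T)$ edges.

Fix a group and a point $q_0$ in it. Call $y(q):=(d(p,q)+1)/2$ the \emph{center} of $q$. All centers in the group lie within $N/200$ of $y(q_0)$. All the geodesics $[p,q]$ share an initial segment of length at least $d(p,q_0)-N/100$; let $f(i)$ be its $i$-th letter. Every index below is within $N/4$ of $y(q_0)$, and so refers to this segment. For each center $y$ we have the reflection identity
\begin{equation}\label{eq:reflect}
f(2y-i)=f(i)^{-1}\qquad\text{if }|i-y|\geq T.
\end{equation}

We claim that there are no five centers at mutual distance more than $2T$. Otherwise, let $y_1<y_2$ be a closest pair among the five, and put $\Delta:=2(y_2-y_1)$. Two of the other three lie on the same side of this pair. By symmetry we may assume that it is the left side, so there is a center $y\leq y_1-\Delta$. Applying (\ref{eq:reflect}) for $y_2$ and then for $y_1$ gives
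\[
f(i)=f(i-\Delta)\qquad\text{if }i\leq y_2-T.
\]
Choose integers $i,i'$ with $i+i'=2y$ and $|i-i'|\leq1$. Since $i'+\Delta\leq y_1+\frac12\leq y_2-T$, this periodicity and (\ref{eq:reflect}) for $y$ give
\[
f(i)=f(i-\Delta)=f(i'+\Delta)^{-1}=f(i')^{-1}.
\]
This is impossible in a reduced word, which proves the claim.

Hence the centers lie in four intervals of length $4T$. Each core lies within $T$ of its center, and the lemma follows.
\end{proof}

The second lemma controls the vertices swept out when many points are multiplied by the same word.

\begin{lem}\label{lem:sweep}
Let $X$ be $A$-thin and let $u$ be a reduced word of length $h\leq\ell$. Write $u_s$ for its prefix of length $s$. There is a partition of $\{0,\ldots,h-1\}$ into at most $CL^2$ intervals $[t_0,t_1)$ with the following property. For each interval, the set $\{x\in X:xu_{t_0}\in X\}$ splits into at most $CA^5$ classes $S$ such that
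\[
W(S):=\{xu_s:x\in S,\ t_0\leq s\leq t_1\}
\]
satisfies
\begin{equation}\label{eq:sweep}
|W(S)\cap B(p,R)|\leq C_1R\qquad\text{for all }p\in F_r,\ R\geq1.
\end{equation}
Here $C_1$ is an absolute constant.
\end{lem}

\begin{proof}
Start with the intervals $[0,1000)$ and $[t,2t)$, where $t=1000\cdot2^i$, all intersected with $[0,h)$. For the first interval, use the color classes of Lemma \ref{lem:cells} with $\delta=1$ and $\delta'=10^4A$. Then (\ref{eq:sweep}) follows from Lemma \ref{lem:cells}(1).

Fix $t=1000\cdot2^i<h$, and consider the points $x\in X$ with $xu_t\in X$. For these, $xu_s\in X$ for all $s\leq t$. Apply Lemma \ref{lem:cells} with $\delta=t/200$ and $\delta'=10At$, and classify $x$ by the colors of $xu_{0.3t}$ and $xu_{0.7t}$. This gives at most $CA^4$ classes. A \emph{cluster} consists of the points of one class for which $xu_{0.3t}$ lies in a given cell. By the choice of $\delta'$, the points $xu_{0.7t}$ of a cluster also lie in a single cell.

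It suffices to prove (\ref{eq:sweep}) for each cluster, after splitting it into $O(A)$ parts. Indeed, the set swept out by a cluster lies within $2t$ of any of its points $xu_{0.3t}$. By Lemma \ref{lem:cells}(1), a ball of radius $R$ meets at most $1+R/t$ of these sets from one class, and each of them then contributes $O(\min\{R,t\})$ points.

Suppose that a cluster contains two points $x\neq x'$. The geodesics $[xu_{0.3t},xu_{0.7t}]$ and $[x'u_{0.3t},x'u_{0.7t}]$ have corresponding endpoints within $t/100$ of each other. So there is an integer $j$ with $0<|j|\leq t/100$ and
\begin{equation}\label{eq:shift}
x'u_s=xu_{s+j}\qquad\text{for }0.31t\leq s\leq0.69t.
\end{equation}
In particular $|j|$ is a period of the subword $u_{0.4t}^{-1}u_{0.6t}$. If this subword has no period of size at most $t/100$, then every cluster is a single point. It sweeps out a geodesic, and we are done.

Otherwise, let $\pi\leq t/100$ be the least period, and put $v:=u_{t/2}^{-1}u_{t/2+\pi}$. The lemma of Fine and Wilf says that a word with periods $\pi$ and $|j|$, of length at least $\pi+|j|$, has period $\gcd(\pi,j)$. Hence $\pi$ divides $j$ in (\ref{eq:shift}), and $x'u_{t/2}=xu_{t/2}v^{j/\pi}$. So the points $xu_{t/2}$ of a cluster lie in one coset of $\langle v\rangle$. They therefore lie on one line $\Lambda$, labelled $\cdots vvv\cdots$.

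Let $t'\leq h$ be maximal such that $u_{t/2}^{-1}u_{t'}$ is a prefix of $vvv\cdots$. It depends only on $u$ and $t$. Cut $[t,2t)$ at the points $t'+\beta$, where $\beta=1,2,4,\ldots$. This produces $O(L)$ intervals $[t_0,t_1)$, of two kinds.

\emph{Case 1: $t_1\leq t'+1$.} Then the cluster sweeps out a subset of $\Lambda\cup\Lambda z$ for a single letter $z$, and (\ref{eq:sweep}) holds.

\emph{Case 2: $t'+\beta\leq t_0<t_1\leq t'+2\beta$.} Consider the points $x$ of the cluster with $xu_{t_0}\in X$. The paths $\{xu_s:t'<s\leq t'+\beta\}$ lie in $X$. They leave $\Lambda$ at the distinct base points $xu_{t'}$, so they are disjoint. Since $X$ is $A$-thin, a segment of $\Lambda$ of length $\beta$ contains at most $2A$ base points. We can therefore split the cluster into $2A+1$ parts, in each of which the base points are more than $\beta$ apart. A ball of radius $R$ meets $O(1+R/\beta)$ of the paths swept out by one part, each in $O(\min\{R,\beta\})$ points. This gives (\ref{eq:sweep}).
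\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mirror}]
Let $\Theta$ be the supremum in the statement, with $C_1$ as in Lemma \ref{lem:sweep}.

\emph{Step 1: fixing an edge of the core.} Let $k(p,q)$ be the length of the core of $(p,q)$. For a power of two $T\leq R$, put $\phi_T(k):=k^{-1}1_{T\leq k<2T}$. For an oriented edge $o$ of $X$, put
\[
M_{T,o}(p,q):=E_X^R(p,q)\,\phi_T(k(p,q))
\]
if $o$ is an edge of the core of $(p,q)$, oriented from $p$ to $q$, and put $M_{T,o}(p,q):=0$ otherwise. Then $E_X^R=\sum_T\sum_oM_{T,o}$. By Lemma \ref{lem:cores}, for fixed $T$ each row and each column is non-zero in at most $CATL$ of the matrices $M_{T,o}$. By Cauchy--Schwarz,
\[
\Big\|\sum_oM_{T,o}\Big\|\leq CATL\max_o\|M_{T,o}\|.
\]
So it suffices to show that $\|M_{T,o}\|\leq(AL)^C\Theta/T$.

\emph{Step 2: fixing a heavy path.} Write $o=(o^-,o^+)$. For $p\in X$ on the side of $o^-$, put $\alpha(p):=p^{-1}o^+$. For $q\in X$ on the side of $o^+$, put $\alpha(q):=q^{-1}o^-$. Let $P$ and $Q$ be the sets of such $p$ and $q$ for which this word has length at most $R$. Then $X_o:=P\cup Q$ is an $A$-thin tree inside $B(o^-,R)$, and $M_{T,o}$ is supported on $P\times Q$.

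The edge $o$ lies in the core of $(p,q)\in P\times Q$ if and only if neither of $\alpha(p),\alpha(q)$ is a prefix of the other. In that case, if their longest common prefix has length $m$, then
\begin{equation}\label{eq:lengths}
d(p,q)=|\alpha(p)|+|\alpha(q)|-1,\qquad k(p,q)=d(p,q)-2m.
\end{equation}

The prefixes of the words $\alpha(x)$, $x\in X_o$, form a rooted tree with at most $2AR^2$ nodes. Join each non-leaf node to one child with the largest number of descendants. This partitions the tree into \emph{heavy paths}. The \emph{rank} of a heavy path is the number of other heavy paths met on the way to the root. The number of descendants at least halves whenever one leaves a heavy path, so all ranks are $O(\log(A\ell))$.

Assign the entry $(p,q)$ to the heavy path that contains the longest common prefix of $\alpha(p)$ and $\alpha(q)$. Entries assigned to different heavy paths of the same rank lie in different rows and in different columns. Hence it suffices to bound the part of $M_{T,o}$ assigned to one heavy path.

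Let $u$ be the leaf at which this path ends. Keep only the $x\in X_o$ for which $\alpha(x)$ begins with the top node of the path. Let $m(x)$ be the length of the longest common prefix of $\alpha(x)$ and $u$. The entries to be bounded are of three types:
\begin{enumerate}
\item[(a)] $m(p)=m(q)<\min\{|\alpha(p)|,|\alpha(q)|\}$, and the next letters of $\alpha(p)$ and $\alpha(q)$ differ;
\item[(b)] $m(q)<m(p)$ and $m(q)<|\alpha(q)|$;
\item[(c)] $m(p)<m(q)$ and $m(p)<|\alpha(p)|$.
\end{enumerate}
In each type, the number $m$ in (\ref{eq:lengths}) depends on only one of $p$ and $q$. By (\ref{eq:BV}), on each type the factor $\phi_T(k(p,q))1_{d(p,q)\leq R}$ therefore agrees with a multiplier of Schur norm at most $CL^2/T$. We disregard this multiplier in the last step.

\emph{Step 3: translating.} The entries of type (a) form a direct sum of blocks, one for each value of $m$. In such a block, $pu_m$ and $qu_m$ lie in $X_o$, and they form a reduced pair exactly when the next letters differ. By (\ref{eq:transl}), the block is a submatrix of $E_{X_o}^{R,\red}$, so its norm is at most $\Theta$.

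For type (b), apply Lemma \ref{lem:sweep} to $X_o$ and $u$. Split the columns $q$ according to the interval $[t_0,t_1)$ containing $m(q)$, and then according to their class $S$. This costs a factor $CA^5L^2$. The set $Y:=X_o\cup W(S)$ is connected and lies in $B(o^-,2R)$, and it is $(A+C_1)$-thin by (\ref{eq:sweep}).

Apply the dyadic decomposition to the condition $m(q)<\min\{m(p),t_1\}$. At the cost of a factor $CL$, we are left with a full rectangle of pairs $(p,q)$ on which
\[
m(q)<t\leq m(p)
\]
for a fixed $t\in(t_0,t_1]$. For such a pair, $pu_t\in X_o$ and $qu_t\in W(S)$. Write $p^{-1}q=u_m\gamma u_m^{-1}$, where $m=m(q)$ and $\gamma$ is the core. The word $u_t$ is a prefix of $\alpha(p)$, and $\alpha(p)$ is a prefix of $u_m\gamma$ because $o$ lies in the core. So $u_t=u_m\gamma_1$ and $\gamma=\gamma_1\gamma_2$ without cancellation, and
\[
(pu_t)^{-1}(qu_t)=\gamma_2\gamma_1.
\]
This word is cyclically reduced and has length at most $d(p,q)$. By (\ref{eq:transl}), the rectangle is a submatrix of $E_Y^{R,\red}$, so its norm is at most $\Theta$. Type (c) is symmetric.
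\end{proof}

\section{Stability of the Schwinger--Dyson equations}\label{sec:stability}

In this section we prove Theorem \ref{thm:stability}, so we assume (\ref{eq:hyp}). We use the notation of \S\ref{sec:mirror} for the trace $\tau$, and put
\[
b(A,R):=\sup\big\{\|E_X^{R'}\|:X\text{ is $A$-thin},\ R'\leq R\big\}.
\]
Since $|E(p,q)|\leq1$, we have $b(A,R)\leq AR$. Also $b(A,R)=0$ for $R<1$.

\begin{lem}\label{lem:reduced}
Let $1\leq R\leq\ell$, and let $Y$ be $A$-thin of diameter at most $4R$. Then
\[
\|E_Y^{R,\red}\|\leq(AL)^C\Big(\varepsilon+b(A,R/2)\big(\varepsilon+b(A,R)\big)\Big).
\]
\end{lem}

\begin{proof}
Let $\Gamma:=(\tau(p^{-1}q))_{p,q\in Y}$, the Gram matrix of $Y$ in $L^2(M,\tau)$. By Lemma \ref{lem:cells} with $\delta=\max\{1,R/4\}$, the tree $Y$ is a union of at most $CA$ cells of diameter at most $R/2$. The norm of a positive semidefinite matrix is at most the sum of the norms of its diagonal blocks, so
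\[
\|\Gamma\|\leq CA\big(1+b(A,R/2)\big).
\]

Choose independent uniform signs $s(z)$, one for each letter, and let $\sigma$ be as in Lemma \ref{lem:Schur}. Put $\xi:=\sum_zs(z)\xi_z$. The matrix $\Xi(p,q):=\tau(\xi p^{-1}q)=\langle q\xi,p\rangle$ has norm at most $\varepsilon\|\Gamma\|$.

Let $p,q\in Y$ with $0<d(p,q)\leq R$. The terms of (\ref{eq:S}) for $u=p^{-1}q$ correspond to the vertices of $[p,q]$. Separating the two endpoints, we get
\begin{equation}\label{eq:SDtree}
\sum_zs(z)S_z(p^{-1}q)=\big(\sigma(p,q)-\sigma(q,p)\big)E(p,q)+N(p,q),
\end{equation}
where $N(p,q)$ is the sum of $(\sigma(k,q)-\sigma(k,p))E(p,k)E(k,q)$ over the interior vertices $k$ of $[p,q]$.

Put $E':=E_Y^{R/2}$ and $E'':=E_Y^R$. If $k\in[p,q]$, then one of $d(p,k)$ and $d(k,q)$ is at most $R/2$. If $k\notin[p,q]$, then $\sigma(k,q)=\sigma(k,p)$. Hence
\[
N(p,q)=\sum_{k\in Y}\big(\sigma(k,q)-\sigma(k,p)\big)\Big(E'(p,k)E''(k,q)+(E''-E')(p,k)E'(k,q)\Big).
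\]
We use this formula to define $N$ on all of $Y\times Y$. It is a sum of four matrix products. Since $|Y|\leq4A\ell$, Lemma \ref{lem:Schur} gives $\|N\|\leq(AL)^Cb(A,R/2)\,b(A,R)$.

By (\ref{eq:hyp}), the left side of (\ref{eq:SDtree}) equals $\Xi(p,q)+\Omega(p,q)$ with $|\Omega(p,q)|\leq\varepsilon/\ell$. Extend $\Omega$ by zero to the other pairs. Its row and column sums show that $\|\Omega\|\leq A\varepsilon$.

Finally, the average of $\sigma(p,q)(\sigma(p,q)-\sigma(q,p))$ over the signs is $1$ if $(p,q)$ is reduced, and $0$ otherwise. Therefore
\[
E_Y^{R,\red}=1_{d\leq R}\circ\E_s\big[\sigma\circ(\Xi+\Omega-N)\big],
\]
and Lemma \ref{lem:Schur} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Suppose first that $\varepsilon\leq1/(8\ell)$. We show that $|\tau(w)|\leq4\varepsilon$ by induction on $|w|$. We may assume that $w$ is cyclically reduced; let $z$ be its first letter. Then $S_z(w)-\tau(w)$ is a signed sum of fewer than $\ell$ products of traces of two shorter non-trivial words. Hence $|\tau(w)|\leq2\varepsilon+\ell(4\varepsilon)^2\leq4\varepsilon$.

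Now let $\varepsilon\geq1/(8\ell)$. Put $J:=\lceil\log_2(8\ell^2)\rceil$, and for $0\leq j\leq J$ put
\[
R_j:=2^{j-J}\ell,\qquad A_j:=3+C_1J(J-j).
\]
Then $A_0\leq CL^2$. By Proposition \ref{prop:mirror} and Lemma \ref{lem:reduced}, there is $K$ with $A_0\leq K\leq L^C$ such that
\begin{equation}\label{eq:recursion}
b(A,R)\leq K\Big(\varepsilon+b(A+C_1,R/2)\big(\varepsilon+b(A+C_1,R)\big)\Big)
\end{equation}
whenever $R\leq\ell$ and $A+C_1\leq A_0$. Since $|\tau(w)|\leq1$, we may assume that $\varepsilon\leq1/(10K^2)$.

We claim that $b(A_j,R_j)\leq5K\varepsilon$ for all $j$. This holds for $j=0$, as $R_0<1$. If it holds for some $j<J$, then (\ref{eq:recursion}) gives
\[
b(A,R_{j+1})\leq2K\varepsilon+\tfrac12\,b(A+C_1,R_{j+1})\qquad\text{whenever }A+C_1\leq A_j.
\]
Iterating $J$ times from $A=A_{j+1}$, and then using the trivial bound, we get
\[
b(A_{j+1},R_{j+1})\leq4K\varepsilon+2^{-J}A_0\ell\leq5K\varepsilon.
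\]
This proves the claim. The segment $[1,w]$ is $3$-thin, so $|\tau(w)|\leq b(3,\ell)\leq5K\varepsilon$.
\end{proof}

\section{Probability bounds}\label{sec:prob}

From now on $\tau=\frac1n\tr$. All the quantities that we estimate are unchanged when the variables are multiplied by scalars of modulus one. We may therefore work in $\U_n$.

\subsection{Proof of Theorem \ref{thm:LD}}

Fix $\zeta\in\{\pm1,\pm i\}$. For $0\leq t\leq1$, let $\E_t$ be the expectation for the probability measure on $\U_n^r$ with density
\[
Z(t)^{-1}\exp\big(n^2t\operatorname{Re}\zeta\tau(w)\big).
\]
Fix a letter $z$. For skew-Hermitian $H$, let $\partial_H$ be the derivative along the flow $z\mapsto e^{sH}z$. This flow preserves Haar measure. Extend $\partial_H$ complex linearly to all matrices $H$. For a reduced word $u=z_1\cdots z_m$,
\[
\partial_Hu=\sum_{i=0}^m\big(1_{z_{i+1}=z}-1_{z_i=z^{-1}}\big)\,z_1\cdots z_i\,H\,z_{i+1}\cdots z_m.
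\]
It follows that $\partial_H\tr u=\tr(H\,\mathcal D_zu)$, where $\mathcal D_zu$ is a signed sum of unitaries, one for each occurrence of $z^{\pm1}$ in $u$. It also follows that $\sum_{a,b}\partial_{e_{ab}}u_{ab}=n^2S_z(u)$, where the $e_{ab}$ are the matrix units. Put
\[
\xi_z:=-\tfrac t2\big(\zeta\,\mathcal D_zw+\bar\zeta\,\mathcal D_z(w^{-1})\big),\qquad\text{so that}\qquad\sum_z\|\xi_z\|\leq2\ell t.
\]
Let $\psi:=S_z(u)-\tau(\xi_zu)$. Integration by parts gives, for every smooth function $\varphi$,
\[
n^2\,\E_t(\psi\varphi)=-\E_t\sum_{a,b}u_{ab}\,\partial_{e_{ab}}\varphi.
\]
Take $\varphi=\bar\psi$. This is a fixed polynomial in normalized traces of words, so $\partial_H\varphi=\tau(HV)$ for a matrix $V$ whose norm is bounded independently of $n$. The right side is then $-\E_t\tau(uV)$. Hence $\E_t|\psi|^2=O_{u,w}(n^{-2})$.

There are finitely many pairs $(z,u)$ with $|u|\leq\ell$. So for fixed $t>0$, the hypothesis (\ref{eq:hyp}) holds with $\varepsilon=2\ell t$, with probability tending to $1$. By Theorem \ref{thm:stability}, with $K=L^C$,
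\[
\limsup_{n\to\infty}\E_t\operatorname{Re}\zeta\tau(w)\leq2K\ell t.
\]
This expectation is bounded by $1$, and it is the derivative of $n^{-2}\log Z(t)$. By Fatou's lemma, $\limsup_nn^{-2}\log Z(t)\leq K\ell t^2$.

We may assume that $\eta\leq1$. Markov's inequality with $t=\eta/(4K\ell)$ gives
\[
\limsup_{n\to\infty}\frac1{n^2}\log\PP\big(\operatorname{Re}\zeta\tau(w)\geq\eta/2\big)\leq-\frac{\eta^2}{16K\ell}.
\]
If $|\tau(w)|\geq\eta$, then this event occurs for one of the four values of $\zeta$.\qed

\subsection{A trajectory estimate}

Let $P_j$ be the orthogonal projection onto the span of the first $j$ standard basis vectors $e_1,\ldots,e_j$, and let $P:=P_{\lfloor n/2\rfloor}$.

\begin{lem}\label{lem:traj}
If $1\leq m\leq n/(100\ell)$, then
\[
\E\prod_{i=1}^m\|(1-P)we_i\|^{-n/5}\leq\exp\big(Cmn+Cm^2\ell^2\big).
\]
\end{lem}

\begin{proof}
Let $v$ be a uniform unit vector in $\C^a$, and let $v'$ be its projection to a subspace of codimension $k$. Then $\|v'\|^2$ has the $\mathrm{Beta}(a-k,k)$ distribution, so
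\begin{equation}\label{eq:beta}
\E\|v'\|^{-n/5}=\prod_{j=a-k}^{a-1}\frac j{j-n/10}\leq2^k\qquad\text{if }a-k\geq n/5.
\end{equation}

By conjugation invariance, we may replace $e_1,\ldots,e_m$ by a uniform orthonormal frame $v_1,\ldots,v_m$ in $P\C^n$. Write $w=z_\ell\cdots z_1$ and reveal the vectors $h_{i,j}:=z_j\cdots z_1v_i$, $0\leq j\leq\ell$, in lexicographic order. Let $Z_{i,j}$ be the span of the vectors preceding $h_{i,j}$. Its dimension is at most $2m\ell\leq n/50$.

Let $j\geq1$. Before $h_{i,j}$ is revealed, the unitary $z_j$ is known on a subspace $V$, and is conditionally Haar distributed on $V^\perp$. We have $z_jV\subseteq Z_{i,j}$. Since $w$ is reduced, also $V\subseteq Z_{i,j-1}$. Thus, modulo $Z_{i,j}$,
\[
h_{i,j}\equiv\dist(h_{i,j-1},V)\,v_{i,j},
\]
where $v_{i,j}$ is a conditionally uniform unit vector in $(z_jV)^\perp$. It follows that
\[
\|(1-P)wv_i\|\geq\dist(v_i,Z_{i,0})\cdot\prod_{j=1}^{\ell-1}\dist(v_{i,j},Z_{i,j})\cdot\dist(v_{i,\ell},Z_{i,\ell}+P\C^n).
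\]
Conditionally on the past, each factor is at least the norm of a projection as in (\ref{eq:beta}). Here $k\leq2m\ell$, except for the last factor, where $k\leq2m\ell+n/2$. Multiplying the conditional expectations proves the lemma.
\end{proof}

\section{Fourier estimates and mixing}\label{sec:Fourier}

We use concentration of measure in the following form \cite[Theorem 5.17]{Mec}. If a real function $f$ on $\U_n^r$ is $\kappa$-Lipschitz for the Hilbert--Schmidt metric, then
\begin{equation}\label{eq:conc}
\PP(f\geq\E f+s)\leq\exp(-cns^2/\kappa^2).
\end{equation}
Throughout this section, $n$ is large in terms of $\ell$.

For $g\in\U_n$, let $\Delta_j(g)$ be its leading principal $j\times j$ minor, and let $X_j(g):=j^{-1/2}\|P_jgP_j\|_{\mathrm{HS}}$. By the inequality of arithmetic and geometric means, $|\Delta_j|\leq X_j^j\leq1$. For Haar-random $k\in\U_n$, a diagonal entry of $kgk^{-1}$ has mean square $\alpha=\frac{|\tr g|^2+n}{n(n+1)}$. Hence
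\begin{equation}\label{eq:mean}
\E_kX_j(kgk^{-1})^2=\alpha+\frac{j-1}{n-1}(1-\alpha),\qquad\alpha\leq|\tau(g)|^2+\frac1n.
\end{equation}

\subsection{Proof of Theorem \ref{thm:Fourier}}

Let $\sum_ja_j\varpi_j$ be the highest weight of $\rho$, written in terms of the fundamental weights. Let $\mu:=\sum_{j\leq n/2}a_j\varpi_j$, viewed as a partition with rows $\mu_1\geq\mu_2\geq\cdots$. Let $j_1\geq j_2\geq\cdots$ be the lengths of its columns, and let $d_\mu$ be the corresponding degree. Degrees are submultiplicative under addition of dominant weights. After replacing $\rho$ by its dual if necessary, we may therefore assume that $\rho(1)\leq d_\mu^2$.

Define $\mathcal G\in[0,\infty]$ by $|\E\rho(w)|=e^{-\mathcal G}\rho(1)$. The expectation of $w$ in the representation is a scalar, which we may compute on a highest weight vector. The corresponding matrix coefficient is $\prod_j\Delta_j^{a_j}$. Hence
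\begin{equation}\label{eq:minors}
e^{-\mathcal G}\leq\E\prod_k|\Delta_{j_k}(w)|.
\end{equation}
Any of the factors may be omitted from this product.

\emph{The degree.} Put
\[
\omega(k,j):=j\log\frac{2en}{\max\{k,j\}},\qquad D_i:=\log\frac{e\mu_i}n,\qquad B:=\sum_{k\leq n}j_k\leq\frac{n^2}2.
\]
Let $a\leq n$ be a power of two. The columns with index $k\in[a,2a)$, $k\leq n$, form a partition of degree at most
\[
\min\Big\{\binom n{j_a}^a,\binom{n+a}a^{j_a}\Big\}\leq e^{a\,\omega(a,j_a)}.
\]
The function $\omega$ is decreasing in $k$ and increasing in $j$, so $a\,\omega(a,j_a)\leq2\sum_{a/2<k\leq a}\omega(k,j_k)$. The columns with $k>n$ form a partition of degree at most $\prod_{\mu_i>n}\binom{\mu_i}n$. Altogether,
\begin{equation}\label{eq:degree}
\log d_\mu\leq2\sum_{k\leq n}\omega(k,j_k)+n\sum_{\mu_i>n}D_i.
\end{equation}
We now prove three lower bounds for $\mathcal G$.

\emph{Small columns.} Call a non-empty column $k$ \emph{small} if $s_k:=\max\{k,j_k\}\leq n/(C_2\ell)^8$, where $C_2$ is a large absolute constant. The function $X_j(w)$ is $\ell/\sqrt j$-Lipschitz. Since $\E|\tr w|^2=O_\ell(1)$ by \cite[Lemma 8.4]{AGL}, equation (\ref{eq:mean}) gives $\E X_j(w)^2\leq3j/n$. Put $p_k:=2\sqrt{nk}$. By (\ref{eq:conc}), for a small column,
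\[
\|X_{j_k}(w)\|_{L^{j_kp_k}}\leq\sqrt{3j_k/n}+C\ell\sqrt{p_k/n}\leq C\ell(s_k/n)^{1/4}\leq(s_k/n)^{1/8}.
\]
As $\sum_{k\leq n}1/p_k\leq1$, H\"older's inequality in (\ref{eq:minors}) yields
\begin{equation}\label{eq:G1}
\mathcal G\geq\frac1{16}\sum_{k\text{ small}}\omega(k,j_k).
\end{equation}
If all non-empty columns are small, then (\ref{eq:degree}) and (\ref{eq:G1}) prove the theorem. We may therefore assume that $B\geq n/(C_2\ell)^8$. The columns $k\leq n$ that are not small satisfy $\omega(k,j_k)\leq CLj_k$.

\emph{The first $n$ columns.} Suppose that $|\tau(g)|\leq\frac12$ and $j\leq n/2$. On a Haar-random conjugate of $g$, the function $X_j$ has mean square at most $\frac23$, by (\ref{eq:mean}). It is $2/\sqrt j$-Lipschitz in the conjugating element. By (\ref{eq:conc}), the mean of $|\Delta_j|^n$ on the conjugacy class of $g$ is at most
\[
0.9^{jn}+e^{-cjn}\leq e^{-c'jn}.
\]
By H\"older's inequality, $e^{-\mathcal G}\leq e^{-c'B}+\PP(|\tau(w)|>\frac12)$. Theorem \ref{thm:LD} now gives
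\begin{equation}\label{eq:G2}
\mathcal G\geq c\min\{B,\ n^2/\ell^*\},\qquad\text{where }\ell^*:=\ell L^C.
\end{equation}

\emph{Long rows.} By Hadamard's inequality, $|\Delta_j(w)|\leq\prod_{i\leq j}\|Pwe_i\|$ for $j\leq n/2$. Put $y_i:=\|(1-P)we_i\|$. The inequality $e^{-x}\leq(s/ex)^s$, with $s=n/10$, gives
\[
\|Pwe_i\|^{\mu_i}\leq e^{-\mu_iy_i^2/2}\leq e^{-nD_i/10}\,y_i^{-n/5}.
\]
So (\ref{eq:minors}) and Lemma \ref{lem:traj}, applied to the first $m\leq n/(100\ell)$ non-empty rows, give
\[
\mathcal G\geq\frac n{10}\sum_{i\leq m}D_i-Cmn-Cm^2\ell^2.
\]
Let $C_3$ be a large absolute constant and let $C_3\leq H\leq C_3\ell$. Take $m$ to be the smaller of $\#\{i:D_i>H\}$ and $\lfloor Hn/(100C_3\ell^2)\rfloor$. Then the two error terms add up to at most $mnH/20$. There are at most $n$ rows and the $D_i$ are non-increasing, so
\begin{equation}\label{eq:G3}
\mathcal G\geq\frac n{20}\sum_{i\leq m}D_i\geq\frac{cH}{\ell^2}\,n\sum_{D_i>H}D_i.
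\end{equation}

\emph{Conclusion.} The rows with $\mu_i>n$ and $D_i\leq H$ contribute at most $HB$ to (\ref{eq:degree}). Combining this with (\ref{eq:G1}) and (\ref{eq:G3}), we obtain
\begin{equation}\label{eq:master}
\log\rho(1)\leq C\Big((H+L)B+\frac{\ell^2}H\,\mathcal G\Big)\qquad\text{for all }H\in[C_3,C_3\ell].
\end{equation}

If $B\leq n^2/\ell^*$, then $B\leq C\mathcal G$ by (\ref{eq:G2}). Taking $H=C_3\ell$ gives $\mathcal G\geq c\log\rho(1)/\ell$, which suffices.

Otherwise, (\ref{eq:G2}) gives
\[
\mathcal G\geq\frac{cn^2}{\ell^*}\geq\frac{c\log\rho(1)}{(1+D)\ell^*}.
\]
This is the first term in the definition of $\epsilon$. If $D=O(L)$, the second term exceeds the first by a factor $O(L^2)$ at most, and we are done. If $D$ is larger than a large multiple of $L$, take $H=\min\{cD,C_3\ell\}$ with $c$ small. The term involving $B$ in (\ref{eq:master}) is then at most $\frac12\log\rho(1)$. Hence $\mathcal G\geq c\min\{D,\ell\}\,\ell^{-2}\log\rho(1)$.\qed

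\subsection{Proof of Theorem \ref{thm:mixing}}

By Theorem \ref{thm:Fourier}, for large $n$ we have $|\E\rho(w_i)|\leq\rho(1)^{1-\epsilon}$ for all $i$ and $\rho$, with $\epsilon=\ell^{-3/2}L^{-C}$. Let $t\geq3/\epsilon$. By Fourier inversion, the convolution has a density $f$ with
\[
\|f-1\|_\infty\leq\sum_{\rho\neq1}\rho(1)^2\prod_{i=1}^t\frac{|\E\rho(w_i)|}{\rho(1)}\leq\sum_{\rho\neq1}\rho(1)^{-1}.
\]
Every non-trivial irreducible character of $\SU_n$ has degree at least $n$. For large $n$, at most $\sqrt d$ irreducible characters have degree at most $d$, by \cite[Corollary 3]{GLM}. So the last sum is $O(n^{-1/2})$.\qed

\subsection{Optimality of the bounds}\label{subsec:optimal}

For large $n$, the $(\ell-1)$-fold convolution of the word measure of $x^\ell$ has unbounded density \cite[Proposition 7.5]{AGL}. So the exponent in Theorem \ref{thm:Fourier} cannot be replaced by a large multiple of $1/\ell$ in the range $D\geq\ell$. The next proposition deals with Theorem \ref{thm:LD} and with bounded $D$.

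\begin{prop}\label{prop:optimal}
Let $w=x^\ell$, evaluated on $\U_n$.
\begin{enumerate}
\item If $0<\eta\leq\frac13$, then $\liminf_nn^{-2}\log\PP(|\tr w|\geq\eta n)\geq-9\eta^2/(4\ell)$.
\item If $\ell$ is large and $n$ is large in terms of $\ell$, then some irreducible character satisfies $e^{cn^2}\leq\rho(1)\leq16^{n^2}$ and $|\E\rho(w)|\geq\rho(1)^{1-CL/\ell}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Hiai and Petz \cite{HP}, the empirical eigenvalue distribution $\nu$ of a Haar unitary satisfies a large deviation principle with speed $n^2$ and rate $\sum_{k\geq1}|\hat\nu(k)|^2/k$. Item (1) follows by considering a neighborhood of the density $1+3\eta\cos\ell\theta$.

In the same way, the Poisson kernel in the variable $\ell\theta$, with parameter $1-\frac1{2\ell}$, shows that $\PP(|\tau(w)|\geq1-1/\ell)\geq e^{-CLn^2/\ell}$. So the function $\varphi:=|\tau|^{2n^2}$ satisfies
\[
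\E\varphi(w)\geq e^{-CLn^2/\ell}.
\]
Write $\varphi=\sum_\rho b_\rho\,\rho/\rho(1)$, where $b_\rho\geq0$ and $\sum_\rho b_\rho=1$. The characters that occur are indexed by pairs of partitions of size at most $n^2$. There are $e^{O(n)}$ of them, and their degrees are at most $16^{n^2}$.

By (\ref{eq:conc}), $\int_{\U_n}\varphi\leq e^{-4cn^2}$ for some $c>0$, and so $b_\rho\leq\rho(1)^2e^{-4cn^2}$. Hence the characters of degree below $e^{cn^2}$ have total weight at most $e^{-cn^2}$. For large $\ell$, one of the other characters must satisfy $|\E\rho(w)|/\rho(1)\geq\frac12e^{-CLn^2/\ell}$. This proves (2).
\end{proof}

\end{document}
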